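\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\cL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}

\title[Quasiconformal Rigidity of Distributions with Free Symbol]{Quasiconformal Rigidity of Distributions with Free Tanaka Symbol and Cartan's Equivalence Problem}
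\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the local equivalence problem for distributions through their Carnot--Carath\'eodory metrics. Our main results are the following. (a) Every quasiconformal homeomorphism between two distributions whose Tanaka symbol is free of step at least $3$ is a smooth equivalence. This covers all $(2,3,5)$ distributions and all rank $2$ distributions of maximal growth in dimensions $8,14,23,\ldots$. For these, the normal Cartan connection of the symplectified distribution is therefore an invariant of the quasiconformal class of the metric. (b) The Regularity Conjecture of Kleiner, M\"uller and Xie holds for every rigid free Carnot group. The proofs rest on a class in the third homology of the free nilpotent Lie algebra, which yields a coercive null Lagrangian for contact maps.
\end{abstract}
\maketitle

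\section{Introduction}

In \cite{DDZ}, N.~Day, B.~Doubrov and I.~Zelenko attached a normal Cartan connection to a rank $2$ distribution $D$ with $5$-dimensional cube, by applying Tanaka--Morimoto theory to its symplectification $\Symp(D)$. Together with \cite{Cartan,DZ09,DayZ}, this solves the local equivalence problem for such distributions at generic points. These constructions differentiate many times, and they concern smooth equivalences only.

A bracket generating distribution also carries a much rougher structure. A scalar product on $D$ defines a Carnot--Carath\'eodory distance $d$, whose local bi-Lipschitz class depends only on $D$. A homeomorphism $f$ between two such spaces is {\it quasiconformal} if
\[
\limsup_{r\to0}\ \frac{\sup\{d'(f(x),f(y)):d(x,y)\le r\}}{\inf\{d'(f(x),f(y)):d(x,y)\ge r\}}
\]
is bounded independently of $x$. Bi-Lipschitz maps are quasiconformal. It is natural to ask whether the Cartan connection is visible in this metric structure. The differentiation theorems of Pansu \cite{Pansu} and Margulis--Mostow \cite{MM} recover the Tanaka symbol, and this was used in \cite{LOW} to give spaces that are not locally quasiconformal to their tangent cones. But the symbol does not distinguish any two $(2,3,5)$ distributions.

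The question is difficult even for flat distributions, that is, for Carnot groups. Such a group is {\it rigid} if its Tanaka prolongation is finite dimensional \cite{OW}. The {\it Regularity Conjecture}, stated by B.~Kleiner, S.~M\"uller and X.~Xie \cite{KMX1}, asserts that quasiconformal maps between open subsets of a rigid Carnot group are smooth. It is known when the graded automorphisms act conformally on the first layer \cite{Pansu,CC}, for products of such groups \cite{KMX1}, and for groups of unipotent upper triangular matrices \cite{KMX3}. J.~Lelmi \cite{Lelmi} proved smoothness for contact maps that are $C^1$ in the Euclidean sense. To our knowledge, the conjecture was open for every rigid free Carnot group, including Cartan's five-dimensional group. Free groups differ from the cases just listed in that every element of $GL_k(\R)$ is a possible value of the differential.

In this paper, for free symbols, we will
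\begin{enumerate}
\item construct a coercive null Lagrangian for contact maps;
\item deduce the Regularity Conjecture for the flat models;
\item show that quasiconformal maps between curved distributions have a continuous horizontal differential;
\item show, in step at least $3$, that these maps are smooth.
\end{enumerate}
This is done in sections \ref{secNull}, \ref{secFlat}, \ref{secCont} and \ref{secSmooth}, respectively. The outcome is the following pair of theorems.

\begin{theorem}\label{thmCurved}
Let $(M,D)$ and $(M',D')$ be smooth distributions of rank $k\ge2$ whose Tanaka symbol at every point is the free nilpotent Lie algebra of step $s\ge3$. Then every quasiconformal homeomorphism $M\to M'$ is a $C^\infty$ diffeomorphism taking $D$ to $D'$.
\end{theorem}

\begin{theorem}\label{thmFlat}
Let $G$ be the free Carnot group of rank $k\ge2$ and step $s\ge2$, where $(k,s)\ne(2,2)$. Then every quasiconformal homeomorphism between open subsets of $G$ is real analytic. Every quasiconformal homeomorphism of $G$ onto itself is a graded automorphism followed by a left translation.
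\end{theorem}

The excluded case is the Heisenberg group, where both conclusions fail \cite{KR}. Theorem \ref{thmCurved} implies, for instance, that the configuration space of one round sphere rolling on another of different radius is locally bi-Lipschitz to its tangent cone exactly when the ratio of the radii is $3$; see Corollary \ref{corFinal}. We do not treat symbols that are not free, and we do not prove the Regularity Conjecture in general.

Several ideas are borrowed. The main analytic input is the pullback theorem of \cite{KMX1,KMX2}, which we combine with Rumin's reduction of the de Rham complex \cite{Rumin}. Null Lagrangians and linearization are classical tools in stability theorems for conformal maps \cite{Resh}. Conjugating translations by the unknown map is analogous to the transport of contact fields in \cite{OW,Lelmi}. In section \ref{secSmooth} we use the rigid curves of Bryant and Hsu \cite{BH}, and a choice of coordinates modeled on Hawking's proof that causal homeomorphisms are smooth \cite{HKM}.

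In section \ref{secPrelim}, we collect facts on free symbols, their infinitesimal symmetries, quasiconformal maps and rescaled charts.

In section \ref{secNull}, we observe that the third homology of a free nilpotent Lie algebra contains a $GL_k$-module whose highest weight is even. Some of its matrix coefficients are therefore sums of squares. This leads to a Caccioppoli inequality.

In section \ref{secFlat}, we show by a Newton iteration that a quasiconformal map which is uniformly close to the identity is smooth. Theorem \ref{thmFlat} follows by conjugating small translations.

In section \ref{secCont}, we pass to curved distributions. By Theorem \ref{thmFlat}, a quasiconformal map is nearly affine at all small scales, and we show that the error decays like a power of the scale.

The last section completes the proof of Theorem \ref{thmCurved}. For $(2,3,5)$ distributions, the map is lifted to the Cartan prolongation, where it is shown to preserve abnormal extremals.

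\section{Preliminaries}\label{secPrelim}

The letters $C$ and $m$ denote constants and exponents that may change from line to line.

\subsection{Free Tanaka Symbols and Their Prolongations}
Fix $k,s\ge2$ with $(k,s)\neq(2,2)$. Let $\m=\m_{-1}\oplus\dots\oplus\m_{-s}$ be the free nilpotent Lie algebra generated by $\m_{-1}=\R^k$, with standard basis $e_1,\dots,e_k$. Put $n=\dim\m$ and $Q=\sum_j j\dim\m_{-j}$. We identify the simply connected group $G$ with $\m$ by the exponential map, and write $\B_r$ for the Euclidean ball of radius $r$ about $0$. The left-invariant field with value $v$ at $0$ is $\hat X_v$. The fields $\hat X_i=\hat X_{e_i}$ span the flat distribution $\hat D$.

Every $B\in GL_k=GL_k(\R)$ extends to a graded automorphism of $G$, also denoted by $B$. The automorphism defined by $rI$ is the dilation $\delta_r$. We write $\|B\|$ for the operator norm on $\R^k$ and call $\|B\|\|B^{-1}\|$ the {\it distortion} of $B$.

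The universal Tanaka prolongation $\g=\bigoplus_j\g_j$ of $\m$ is the algebra of polynomial infinitesimal symmetries of $\hat D$ \cite{Tanaka}. Here $V\in\g_j$ means $\delta_r^*V=r^jV$. The negative part generates the left translations, $\g_0=\mathfrak{gl}_k$, and the non-negative part consists of the fields in $\g$ vanishing at $0$.

\begin{theorem}[\cite{Yamaguchi,Warhurst}]\label{thmProl}
The algebra $\g$ is finite dimensional. It is $\mathfrak{so}(k+1,k)$ if $s=2$, and the split real form of $G_2$ if $(k,s)=(2,3)$. In all other cases $\g_j=0$ for $j>0$.
\end{theorem}

\subsection{The Linearized Equation}
For a vector field $u$ on an open subset of $G$, put
\[
\cL u=\big([\hat X_i,u]\bmod\hat D\big)_{i=1}^k .
\]
In the left-invariant frame, the components of $\cL$ are homogeneous left-invariant operators. Their common polynomial kernel is $\g$.

\begin{lemma}\label{lemFactor}
Let $P$ be a linear differential operator with smooth coefficients, acting on vector fields. If $P$ annihilates $\g$, then $P=P'\circ\cL$ for another such operator $P'$.
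\end{lemma}

\begin{proof}
Scalar left-invariant operators on vector fields form the graded module $U(\m)\otimes\m^*$. Evaluation at $0$ pairs it with the polynomial vector fields, and the pairing is perfect in each degree. Let $\mathcal I$ be the graded submodule generated by the components of $\cL$. Its annihilator consists of the polynomial fields $u$ for which $\cL u$ vanishes to infinite order at $0$, so it equals $\g$. Hence the annihilator of $\g$ is $\mathcal I$.

Write a component of $P$ in the left-invariant frame and freeze its coefficients at a point $x$. Since $\g$ is preserved by left translations, the resulting operator $P_x$ annihilates $\g$. Thus $x\mapsto P_x$ is a smooth map into a finite dimensional subspace of $\mathcal I$. Expand it in a basis of that subspace.
\end{proof}

In particular, there is $m_0$ such that the Euclidean derivatives satisfy
\begin{equation}\label{eqFinite}
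\partial^\alpha u=P_\alpha\cL u\qquad\text{for }|\alpha|=m_0 .
\end{equation}
So $u$ is smooth whenever $\cL u$ is, and every distributional solution of $\cL u=0$ on a ball belongs to $\g$.

\subsection{Quasiconformal Maps and Pansu Pullback}
We use the following standard facts \cite{Pansu,MM,HK,HKST}. A quasiconformal map $f$ between equiregular sub-Riemannian manifolds of the same homogeneous dimension is locally quasisymmetric. That is, locally $d(x,y)\le t\,d(x,z)$ implies $d'(fx,fy)\le\eta(t)\,d'(fx,fz)$, for a homeomorphism $\eta$ of $[0,\infty)$. Hence $f$ is locally H\"older continuous, and $f^{-1}$ is locally quasisymmetric as well.

A quasiconformal map $g$ between open subsets of $G$ belongs to the horizontal Sobolev space $W^{1,p}_{loc}$ for some $p>Q$. At almost every point it has a Pansu differential $A\in GL_k$, which obeys the chain rule and satisfies
\begin{equation}\label{eqContact}
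\hat X_ig=\sum_jA_{ji}\,\hat X_j\circ g .
\end{equation}
The distortion of $A$ is essentially bounded, and we call its essential supremum the distortion of $g$.

Give weight $j$ to the left-invariant $1$-forms dual to $\m_{-j}$. Then $d=d_0+(\text{terms raising the weight})$, where $d_0$ is the pointwise Chevalley--Eilenberg differential. The {\it Pansu pullback} of a form $\alpha$ is $g_P^*\alpha(x)=A(x)^*\alpha(g(x))$, computed in the left-invariant frame.

\begin{theorem}[Kleiner--M\"uller--Xie \cite{KMX1,KMX2}]\label{thmPull}
Let $g:U\to G$ be in $W^{1,p}_{loc}$ with $p>Q$. Let $\alpha$ be a smooth $j$-form on $G$ and $\beta$ a smooth compactly supported $(n-j-1)$-form on $U$. Suppose that $\alpha,d\alpha,\beta,d\beta$ have weights at least $a,a',b,b'$, where $a'+b\ge Q$ and $a+b'\ge Q$. Then
\[
\int g_P^*d\alpha\wedge\beta=(-1)^{j+1}\int g_P^*\alpha\wedge d\beta .
\]
\end{theorem}

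\subsection{Rescaled Charts}\label{secCharts}
Let $D$ have constant symbol $\m$, and let $X_1,\dots,X_k$ be a local frame of $D$, which we declare orthonormal. Substituting $X_i$ for $e_i$ in brackets of length at most $s$ defines a linear map $v\mapsto v\cdot X$ from $\m$ to vector fields. For $B\in GL_k$, put
\[
\phi_{x,B}(p)=\exp\big((Bp)\cdot X\big)(x),\qquad X^{x,B}_v=\phi_{x,B}^*\big((Bv)\cdot X\big),\qquad\phi_{x,r}=\phi_{x,rI}.
\]
By nilpotent approximation in canonical coordinates \cite{RS,Bell}, the field $X_v^{x,rB}$ extends smoothly in $(x,B,r)$ to $r=0$, where it equals $\hat X_v$. Thus
\begin{equation}\label{eqApprox}
X^{x,rB}_{e_i}=\hat X_i+r\kappa_i(x,B)+O(r^2)
\end{equation}
in $C^\infty_{loc}$, locally uniformly in $(x,B)$. The identity $\phi_{x,trB}=\phi_{x,rB}\circ\delta_t$ gives $\delta_t^*\kappa_i=\kappa_i$. The rescaled distances converge locally uniformly to the distance of $G$, and the ball-box theorem holds uniformly. For $B$ of bounded distortion and bounded $p,w$, we also get
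\begin{equation}\label{eqTrans}
\phi_{x,B}^{-1}\,\phi_{y,B}(w)=\exp(X_w^{x,B})(p)=p\cdot w+O(\|B\|),\qquad y=\phi_{x,B}(p).
\end{equation}

\section{A Coercive Null Lagrangian}\label{secNull}

\subsection{A Class in the Third Homology}

\begin{definition}
A {\it null Lagrangian of degree $j$ and weight $w$} is a linear combination of functions $h$ on $GL_k$ of the form $h(A)\,\vol=A^*\omega\wedge\beta$. Here $\omega$ is a closed left-invariant $j$-form of weight $w$, and $\beta$ is a closed left-invariant $(n-j)$-form of weight $Q-w$.
\end{definition}

Such a function is a homogeneous polynomial of degree $w$ in $A$. Since $\m$ is unimodular, $\beta=\iota_c\vol$ is closed exactly when $c\in\Lambda^j\m$ is a cycle, and then $h(A)=\pm\omega(Ac)$. For example, the entries of $A$ are null Lagrangians of degree $1$.

Let $v=e_1^{\otimes(s-2)}\otimes(e_1\wedge e_2)\in(\R^k)^{\otimes(s-2)}\otimes\Lambda^2\R^k$, a unit vector for the natural scalar product.

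\begin{lemma}\label{lemSquare}
For every $o\in O(k)$ and every quadratic form $q$, the function $A\mapsto q(Aov)$ is a null Lagrangian of degree $3$ and weight $2s$.
\end{lemma}

\begin{proof}
Consider
\[
c=e_1\wedge\ad_{e_1}^{s-2}e_2\wedge\ad_{e_1}^{s-1}e_2\in\Lambda^3\m .
\]
The last factor is central and is the bracket of the first two, so $c$ is a cycle. It is a highest weight vector for $GL_k$, of weight $(2s-2,2,0,\dots,0)$. Let $W$ be the irreducible module that it generates.

This weight does not occur in $\Lambda^4\m$. Indeed, a decomposable element of this weight has at most two factors involving $e_2$, and at most one other factor, namely $e_1$. So $c$ is not a boundary, and $W$ meets the boundaries trivially. Every linear form on $W$ therefore extends to a cocycle of weight $2s$. It follows that all matrix coefficients of $W$ are null Lagrangians.

The tensor $v\otimes v$ is also a highest weight vector of weight $(2s-2,2,0,\dots,0)$, so it generates a module isomorphic to $W$. Finally, $q(Aov)$ is a linear form evaluated on $Ao(v\otimes v)$.
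\end{proof}

\begin{prop}\label{propCoercive}
For every $K\geq1$ there is a function $N$, which is a constant plus null Lagrangians of degree $1$ and of degree $3$ and weight $2s$, such that $N(I)=0$ and
\[
N(A)\ge C^{-1}\|A-I\|^2(1+\|A\|)^{2s-2}
\]
for all $A$ of distortion at most $K$.
\end{prop}

\begin{proof}
Using the Haar probability measure on $O(k)$, put
\[
N_0(A)=\int|Aov|^2do,\qquad N_1(A)=\int\big(|Aov|^2-\langle Aov,ov\rangle^2\big)do .
\]
Both are null Lagrangians by Lemma \ref{lemSquare}, and $N_1\ge0$. If $N_1(A)=0$, then $A$ preserves every line $\R\,ov$. For $s\ge3$, it then preserves every line in $\R^k$. For $s=2$, it preserves every plane in $\R^k$, and $k\ge3$. In both cases $A$ is scalar. The same argument, applied to the Lie algebra action, shows that the kernel of the Hessian of $N_1$ at $I$ consists of the scalar matrices.

The function $N_0$ is invariant under conjugation by $O(k)$, and $N_0(\lambda I)=\lambda^{2s}$. Hence its differential at $I$ is $\frac{2s}{k}\tr$. So
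\[
N_2(A)=N_0(A)-1-\tfrac{2s}k(\tr A-k)
\]
has a critical point at $I$, with value $0$. On scalar matrices it equals $\lambda^{2s}-1-2s(\lambda-1)$, which is positive for $\lambda\ne1$ and has positive second derivative at $\lambda=1$.

Put $N=N_2+\mu N_1$. For large $\mu$, the Hessian of $N$ at $I$ is positive definite, so the inequality holds near $I$. Increasing $\mu$ preserves this. For $A$ of distortion at most $K$, we have $N_2(A)\ge C^{-1}\|A\|^{2s}$ when $\|A\|$ is large, and $N_2(A)\ge1$ when $\|A\|$ is small. On the remaining compact set, $N_2$ is positive wherever $N_1$ vanishes. So $N>0$ there for large $\mu$.
\end{proof}

\subsection{Integration by Parts}
In the rest of this section, $g$ is a quasiconformal map defined near $\overline{\B}_2$, of distortion at most $K$, with differential $A$. We regard the displacement $u(x)=g(x)-x$ as a vector field and assume $|u|\le1$. Put
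\[
R=|u|^2+|u|\,\|A-I\|(1+\|A\|)^s .
\]
Expanding \eqref{eqContact} gives $[\hat X_i,u]=\sum_j(A-I)_{ji}\hat X_j+O(|u|^2+|u|\|A-I\|)$. Therefore
\begin{equation}\label{eqLin}
|\cL u|\le CR,\qquad|\hat X_iu|\le C(|u|+\|A-I\|).
\end{equation}

The groups $H^0(\m)$, $H^1(\m)$ and $H^2(\m)$ are concentrated in the weights $w_0=0$, $w_1=1$ and $w_2=s+1$, respectively. For $H^2$ this is Hopf's formula. By Poincar\'e duality, $H^{n-j}(\m)$ is concentrated in weight $Q-w_j$ for $j\le2$. Note that $2s>w_2$.

\begin{lemma}\label{lemParts}
Let $h$ be a null Lagrangian of degree $j\in\{1,2,3\}$ and weight $w>w_{j-1}$. There is a linear differential operator $P$ with smooth coefficients, independent of $g$, such that for all $\varphi\in C_c^\infty(\B_2)$,
\[
\Big|\int\varphi\,\big(h(A)-h(I)\big)-\langle Pu,\varphi\rangle\Big|\le C\|\varphi\|_{C^m}\int_{\supp\varphi}R .
\]
\end{lemma}

\begin{proof}
We may assume $h(A)\vol=A^*\omega\wedge\beta$. We first adjust both forms, as in \cite{Rumin}.

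Choose a primitive $\alpha$ of $\omega$ on $G$. If its lowest component has weight less than $w_{j-1}$, that component is $d_0$-closed, hence of the form $d_0\gamma$. Replace $\alpha$ by $\alpha-d\gamma$ and repeat. We obtain a primitive of weight at least $w_{j-1}$. Its component of weight $w_{j-1}$ is $d_0$-closed, since $w>w_{j-1}$.

Next, $d(\varphi\beta)=d\varphi\wedge\beta$ has weight greater than $Q-w$, and its lowest component is $d_0$-closed. If this component has weight less than $Q-w_{j-1}$, write it as $d_0\gamma$ using a fixed right inverse of $d_0$. Replace $\varphi\beta$ by $\varphi\beta-\gamma$ and repeat. We obtain a form $\tilde\beta$, depending on $\varphi$ through a linear differential operator, which equals $\varphi\beta$ plus terms of higher weight. The form $d\tilde\beta$ has weight at least $Q-w_{j-1}$, and its component of that weight is $d_0$-closed.

Theorem \ref{thmPull} applies to $\alpha$ and $\tilde\beta$. On each side only the components of lowest weight contribute. Expanding them in bases of closed left-invariant forms gives
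\[
\int\varphi\,h(A)=\sum_\nu\int a_\nu(g(x))\,h_\nu(A)\,T_\nu\varphi .
\]
Here the $a_\nu$ are smooth functions, the $T_\nu$ are differential operators, and the $h_\nu$ are null Lagrangians of degree $j-1$ and weight $w_{j-1}$. Subtract the same identity for $g=\id$, and write
\begin{align*}
a_\nu(g)h_\nu(A)-a_\nu(x)h_\nu(I)={}&\big(a_\nu(g)-a_\nu(x)\big)\big(h_\nu(A)-h_\nu(I)\big)\\
&+\big(a_\nu(g)-a_\nu(x)\big)h_\nu(I)+a_\nu(x)\big(h_\nu(A)-h_\nu(I)\big).
\end{align*}
The first term is $O(R)$, because $h_\nu$ is a polynomial of degree at most $s+1$. The second is linear in $u$ up to $O(|u|^2)$. The third vanishes if $j=1$. If $j>1$, it is covered by induction on $j$, with the test function $a_\nu T_\nu\varphi$.
\end{proof}

\subsection{The Caccioppoli Inequality}

\begin{prop}\label{propCacc}
For $1\le r<r'\le2$,
\[
\int_{\B_r}\big(\|A-I\|^2+R\big)\le\frac{C}{(r'-r)^m}\int_{\B_{r'}}|u|^2 .
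\]
\end{prop}

\begin{proof}
By linearity, Lemma \ref{lemParts} holds for the function $N$ of Proposition \ref{propCoercive}, with some operator $P$. Apply it to the flow $g=\exp(tV)$ of a field $V\in\g$. Then $N(A)$ and $R$ are $O(t^2)$, while $u=tV+O(t^2)$. Hence $PV=0$. By Lemma \ref{lemFactor}, $P=P'\cL$. So for general $g$, the bound \eqref{eqLin} gives
\begin{equation}\label{eqKey}
\int\varphi\,N(A)\le C\|\varphi\|_{C^m}\int_{\supp\varphi}R .
\end{equation}

Proposition \ref{propCoercive} gives $\|A-I\|(1+\|A\|)^s\le C(N^{1/2}+N^{3/4})$, since $s\ge2$. By Young's inequality and $|u|\le1$, for every $\Lambda\ge1$,
\begin{equation}\label{eqYoung}
\Lambda R\le\tfrac12N(A)+C\Lambda^4|u|^2 .
\end{equation}
Take in \eqref{eqKey} a cutoff function equal to $1$ on $\B_r$ and supported in $\B_{r'}$. We obtain
\[
\int_{\B_r}N(A)\le\frac12\int_{\B_{r'}}N(A)+\frac{C}{(r'-r)^m}\int_{\B_{r'}}|u|^2 .
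\]
The integrals are finite, because $2s\le Q$. The standard iteration over intermediate radii \cite[Lemma V.3.1]{Gia} removes the first term on the right. Finally, use Proposition \ref{propCoercive} and \eqref{eqYoung} with $\Lambda=1$.
\end{proof}

\section{Regularity for Flat Distributions}\label{secFlat}

\subsection{Maps Close to the Identity}
Fix a norm on $\g$.

\begin{lemma}\label{lemStep}
There is $\nu>0$ with the following property. Let $g$ be as in Proposition \ref{propCacc}, let $1\le r<r'\le2$, and put $\ve=\|u\|_{L^2(\B_{r'})}$. Then there is $V\in\g$ with
\[
\|u-V\|_{L^2(\B_r)}\le C(r'-r)^{-m}\ve^{1+\nu}.
\]
\end{lemma}

\begin{proof}
We may assume $0<\ve\le1$. Put $\ell=r'-r$. By Proposition \ref{propCacc} and \eqref{eqLin}, on $\B_{r+\ell/2}$ we have
\[
\|\hat X_iu\|_{L^2}\le C\ell^{-m}\ve,\qquad\|\cL u\|_{L^1}\le C\ell^{-m}\ve^2 .
\]
Let $u_\sigma$ be the Euclidean mollification of $u$ at a scale $\sigma\le\ell/8$. H\"ormander's subelliptic estimate \cite{Hor} bounds a cutoff of $u$ in a Euclidean Sobolev space $H^b$ with $0<b\leq1$. Hence $\|u-u_\sigma\|_{L^2(\B_r)}\le C\ell^{-m}\sigma^b\ve$. By \eqref{eqFinite}, the derivatives of $u_\sigma$ of order $m_0$ are bounded on $\B_r$ by $C\ell^{-m}\sigma^{-m}\ve^2$. Taylor's formula gives a polynomial field $p$ of degree less than $m_0$ with
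\[
\|u-p\|_{L^2(\B_r)}\le\Delta:=C\ell^{-m}\big(\sigma^b\ve+\sigma^{-m}\ve^2\big).
\]

On the finite dimensional space of such fields, the kernel of $\cL$ is contained in $\g$. So the distance from $p$ to $\g$ is controlled by the pairings of $\cL p$ with finitely many fixed test functions on $\B_1$. Writing $\cL p=\cL u+\cL(p-u)$ shows that these pairings are at most $C\Delta$. Now take $\sigma=\frac\ell8\,\ve^{1/(m+b)}$.
\end{proof}

\begin{prop}\label{propEps}
For every $K$ there is $\ve_*>0$ with the following property. Let $g:\B_3\to G$ be quasiconformal with distortion at most $K$, and suppose that $\ve:=\sup|g-\id|\le\ve_*$. Then $g=\exp V$ on $\B_1$ for some $V\in\g$ with $|V|\le C\ve$.
\end{prop}

\begin{proof}
Put $r_j=1+2^{-j}$ and $g_0=g$. Given $g_j$ with displacement $u_j$, let $\ve_j=\|u_j\|_{L^2(\B_{r_j})}$. Apply Lemma \ref{lemStep}, with distortion bound $2K$, to the radii $r_{j+1}<r_j$. Call the resulting field $V_j$, and put
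\[
g_{j+1}=\exp(-V_j)\circ g_j .
\]
As long as $2^{mj}\ve_j^\nu\le1$, we have $|V_j|\le C\ve_j$. Moreover $u_{j+1}=u_j-V_j+O(|V_j||u_j|+|V_j|^2)$. Taking $\nu\le1$, we get
\[
\ve_{j+1}\le C2^{mj}\ve_j^{1+\nu}.
\]
If $\ve_*$ is small, induction gives $\ve_j\le\ve_02^{-mj/\nu}$ and $\sum|V_j|\le C\ve$. The second bound also ensures that all $g_j$ have distortion at most $2K$ and displacement at most $1$ on $\overline\B_2$. So the iteration can be continued indefinitely.

The products $\exp(-V_j)\cdots\exp(-V_0)$ converge in the local Lie group of $\g$ to some $\exp(-V)$ with $|V|\le C\ve$. Since $g_j\to\id$ in $L^2(\B_1)$, we obtain $g=\exp V$ on $\B_1$.
\end{proof}

\subsection{Conjugating Translations}

\begin{proof}[Proof of Theorem \ref{thmFlat}]
Let $f$ be quasiconformal near $x_0$, with distortion $K$. After a translation and a dilation, $f(x_0)=0$ and $f^{-1}$ is defined on $\B_4$. Let $L_h$ be left translation by $h$. For $h$ near $0$, the maps
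\[
g_h=f\circ L_h\circ f^{-1}
\]
are defined on $\B_3$ and have distortion at most $K^2$. They tend uniformly to the identity as $h\to0$. By Proposition \ref{propEps}, $g_h=\exp V(h)$ on $\B_1$, where $V(h)\to0$ as $h\to0$.

The local action of $\g$ is effective, and $g_{hh'}=g_hg_{h'}$. So $h\mapsto\exp V(h)$ is a continuous local homomorphism of Lie groups, and is therefore analytic. Hence $f(h\cdot x_0)=\exp V(h)(0)$ is analytic in $h$. The same applies to $f^{-1}$.

For the last assertion, Cowling and Ottazzi \cite{CO} proved that a smooth quasiconformal homeomorphism of a rigid Carnot group onto itself is a graded automorphism followed by a left translation.
\end{proof}

\section{Continuity of the Horizontal Differential}\label{secCont}

Let $D$ and $D'$ have constant symbol $\m$, and let $f:M\to M'$ be quasiconformal. We work near a point $x_0$ and its image, with the charts $\phi$ and $\phi'$ of section \ref{secCharts}. The goal of this section is the following proposition.

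\begin{prop}\label{propCont}
There is a continuous map $A$ from a neighborhood of $x_0$ to $GL_k$ such that
\[
g_{x,r}:=(\phi'_{f(x),rA(x)})^{-1}\circ f\circ\phi_{x,r}\longrightarrow\id\qquad\text{as }r\to0,
\]
uniformly on compact subsets of $G$ and uniformly in $x$. If $\g_1=0$, then $g_{x,r}=\id+O(r)$, and $A$ is Lipschitz with respect to $d$.
\end{prop}

\subsection{The Deviation from Affine Maps}
Let $\varrho(x,r)$ be the diameter of the image under $f$ of the $d$-ball of radius $r$ about $x$. Then $\varrho(x,r)\le Cr^a$ for some $0<a\le1$. Define
\[
e(x,r)=\inf_{B\in GL_k}\ \sup_{|p|\le1}\big|(\phi'_{f(x),B})^{-1}f\phi_{x,r}(p)-p\big| .
\]
If the supremum is small for some $B$, then quasisymmetry and the ball-box theorem force all singular values of $B$ to be comparable to $\varrho(x,r)$. So when $e(x,r)$ is small, the infimum is attained at a matrix $B(x,r)$ of bounded distortion.

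\begin{lemma}\label{lemBlow}
As $r\to0$, $e(x,r)\to0$ uniformly for $x$ near $x_0$.
\end{lemma}

\begin{proof}
Take any sequence $(x_j,r_j)$ with $r_j\to0$, and put $\varrho_j=\varrho(x_j,r_j)$. The maps $(\phi'_{f(x_j),\varrho_j})^{-1}f\phi_{x_j,r_j}$ fix $0$ and take the unit ball to a set of diameter $1$. They are uniformly quasisymmetric on sets exhausting $G$, for distances converging to that of $G$. A subsequence therefore converges locally uniformly to a quasisymmetric homeomorphism of $G$ onto itself. By Theorem \ref{thmFlat}, the limit is a graded automorphism.
\end{proof}

Let $y=\phi_{x,r}(p)$ with $|p|\le\frac12$, and let $t\in\{\frac12,1\}$. For $w\in\m_{-1}$ of small fixed length, we can compute $f(\phi_{y,tr}(w))$ using either $B(x,r)$ or $B(y,tr)$. Comparing the $\m_{-1}$-components of the two results by means of \eqref{eqTrans} gives
\begin{equation}\label{eqComp}
\big\|t^{-1}B(x,r)^{-1}B(y,tr)-I\big\|\le C\big(e(x,r)+e(y,tr)+r+\varrho(x,r)\big).
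\end{equation}

\subsection{Linearization}

\begin{lemma}\label{lemLinear}
Let $x_j$ be points near $x_0$, and let $r_j\to0$ and $\ve_j\to0$. Assume that $r_j+\varrho(x_j,r_j)=o(\ve_j)$, and that $e(y,\rho)\le\ve_j$ for all $y\in\phi_{x_j,r_j}(\B_1)$ and $\rho\le r_j$. Then for each $0<\theta\le\frac14$,
\[
\limsup_{j}\ \ve_j^{-1}e(x_j,\theta r_j)\le C_1\theta,
\]
where $C_1$ depends only on $\m$. If $\g_1=0$, we can take $C_1=0$.
\end{lemma}

\begin{proof}
We omit the index $j$ and pass to subsequences freely. Put $B=B(x,r)$ and $g=(\phi'_{f(x),B})^{-1}f\phi_{x,r}$. Let $u=g-\id$, so that $|u|\le\ve$ on $\B_1$. The frames $X^{x,r}$ and $X'^{f(x),B}$ differ from $\hat X$ by $o(\ve)$ in $C^\infty_{loc}$. In this proof, $d$ and $d'$ are the distances that these frames define.

{\it Step 1: a H\"older estimate.} We claim that for $p,q\in\B_{1/2}$,
\begin{equation}\label{eqHolder}
|u(q)-u(p)|\le C\ve\,d(p,q)^{3/4},\qquad d'(g(p),g(q))\le C\,d(p,q)^{3/4}.
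\end{equation}
We may assume that $d(p,q)$ is small. Put $y=\phi_{x,r}(p)$ and $B_l=2^lB^{-1}B(y,2^{-l}r)$. By \eqref{eqComp}, $\|B_0-I\|\le C\ve$ and $\|B_l^{-1}B_{l+1}-I\|\le C\ve$. Hence
\[
\|B_l-I\|\le(1+C\ve)^{l+1}-1\le C\ve2^{l/4}.
\]
Choose $l$ with $2^{-l}$ comparable to $d(p,q)$, so that $q=\exp(X^{x,r}_z)(p)$ with $z=\delta_{2^{-l}}w$ and $|w|\le1$. Since $e(y,2^{-l}r)\le\ve$, we have
\[
g(q)=\exp\big(X'^{f(x),B}_{z'}\big)(g(p)),\qquad z'=\delta_{2^{-l}}B_lw',\qquad|w'-w|\le\ve .
\]
This gives the second inequality in \eqref{eqHolder}. It also gives $|z'-z|\le C\ve2^{-3l/4}$. The two frames differ by at most $\ve$, and so do the starting points $p$ and $g(p)$. So the increments $q-p$ and $g(q)-g(p)$ differ by at most $C\ve2^{-3l/4}$, which is the first inequality.

By Arzel\`a--Ascoli, $u/\ve$ converges uniformly on $\B_{1/2}$ to a continuous vector field $V$, with $|V|\le1$ and $V(0)=0$.

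{\it Step 2: the limit lies in $\g$.} Let $\hat\vartheta$ be a left-invariant $1$-form annihilating $\hat D$. Choose a form $\vartheta'=\hat\vartheta+o(\ve)$ annihilating the rescaled distribution $D'$. Let $\gamma(t)$ be a segment of an integral curve of $X^{x,r}_{e_i}$ in $\B_{1/2}$, and put $c=g\circ\gamma=\gamma+u\circ\gamma$.

For any two nearby points, $|\vartheta'_p(q-p)|\le Cd'(p,q)^2$, as one sees by integrating $\vartheta'$ along a horizontal path joining them. So \eqref{eqHolder} gives
\[
\big|\vartheta'_{c(t)}\big(c(t')-c(t)\big)\big|\le C|t'-t|^{3/2}.
\]
Hence the Riemann--Stieltjes integral $\int\vartheta'_c(dc)$ vanishes. The function $u\circ\gamma$ has $C^{3/4}$ norm $O(\ve)$. Young's inequality $|\int F\,dH|\le C\|F\|_{C^{3/4}}\|H\|_{C^{3/4}}$ \cite{Young} thus allows us to expand this integral to first order in $u$, with error $o(\ve)$. The term of order zero is also $o(\ve)$. After an integration by parts, we get
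\[
\hat\vartheta(u)\Big|_{\partial\gamma}+\int d\hat\vartheta(u,\dot\gamma)\,dt=o(\ve).
\]
Divide by $\ve$ and pass to the limit. Then $\hat X_i(\hat\vartheta(V))+d\hat\vartheta(V,\hat X_i)=0$ along every integral curve of $\hat X_i$. This says that $\cL V=0$ in the distributional sense. By \eqref{eqFinite}, $V\in\g$.

{\it Step 3: rescaling.} Since $V(0)=0$, we have $V=\sum_{i\ge0}V_i$ with $V_i\in\g_i$ and $|V_i|\le C$. At the scale $\theta r$, use the matrix $\theta Be^{\ve V_0}$. On $\B_1$,
\[
e^{-\ve V_0}\circ\delta_\theta^{-1}\circ g\circ\delta_\theta-\id=\ve\sum_{i\ge1}\theta^iV_i+o(\ve).
\]
Both assertions follow.
\end{proof}

\subsection{Decay of the Deviation}

\begin{proof}[Proof of Proposition \ref{propCont}]
Fix a small $r_0$. Fix $C_0$ such that $\phi_{y,\rho}(\B_1)$ lies within distance $C_0\rho/2$ of $y$, and put
\[
E(r)=\sup\{e(y,\rho):\ \rho\le r,\ d(y,x_0)\le r_0+C_0r\}.
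\]
The function $E$ is monotone, and $E(r)\to0$ by Lemma \ref{lemBlow}. If $(y,\rho)$ is admissible for $E(\theta r)$, then all pairs needed to apply Lemma \ref{lemLinear} at $(y,\rho/\theta)$ are admissible for $E(r)$.

Choose $\theta$ with $C_1\theta<\frac12$. Lemma \ref{lemLinear}, applied along sequences with $\ve=E(r)+r^{a/2}$, shows that
\[
E(\theta r)\le\tfrac12\big(E(r)+r^{a/2}\big)
\]
for all small $r$. Hence $E(r)\le Cr^b$ for some $0<b\le a$. By \eqref{eqComp}, $B(x,r)/r$ converges uniformly to an invertible matrix $A(x)$, and
\begin{equation}\label{eqRate}
\|B(x,r)/r-A(x)\|\le Cr^b,\qquad\|A(x)-A(y)\|\le Cd(x,y)^b .
\end{equation}
This proves the first assertion. It also shows that $\varrho(x,r)\le Cr$.

Now let $\g_1=0$. We claim that $E(r/4)\le\frac18E(r)+Cr$ for small $r$. If not, there are $r_j$ with $E(r_j/4)>\frac18E(r_j)+jr_j$. Then $r_j\to0$ and $r_j=o(E(r_j))$. Lemma \ref{lemLinear} with $\ve_j=E(r_j)$ gives $E(r_j/4)=o(E(r_j))$, a contradiction. The claim yields $E(r)\le Cr$, and so \eqref{eqRate} holds with $b=1$.
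\end{proof}

If $\gamma$ is a $C^1$ horizontal curve with velocity $v(t)\cdot X$, then $\phi_{\gamma(t),h}^{-1}(\gamma(t\pm h))\to\pm v(t)$ as $h\to0^+$. Proposition \ref{propCont} therefore has the following consequence.

\begin{corollary}\label{corCurves}
The curve $f\circ\gamma$ is $C^1$ and horizontal, with velocity $\big(A(\gamma(t))v(t)\big)\cdot X'$. Composition with $f$ is a homeomorphism between the spaces of $C^1$ horizontal curves, with the $C^1$ topology.
\end{corollary}

The second statement uses the first for both $f$ and $f^{-1}$. In the charts defining $g_{x,r}$, the horizontal differential of $g_{x,r}$ is
\[
A_r(p)=A(x)^{-1}A(\phi_{x,r}(p)),
\]
which tends to $I$ locally uniformly.

\section{Smoothness and Invariance of the Cartan Connection}\label{secSmooth}

Assume now that $s\ge3$. By Theorem \ref{thmProl}, either $\g_1=0$ or $(k,s)=(2,3)$. It suffices to prove that $f$ is smooth. Indeed, the same then holds for $f^{-1}$, and $f_*D=D'$ by Corollary \ref{corCurves}.

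\subsection{The Case of Trivial First Prolongation}

\begin{prop}\label{propTrivial}
If $\g_1=0$, then $f$ is smooth.
\end{prop}

\begin{proof}
Fix $x$, and write $g_{x,r}=\id+rV_r$ and $A_r=I+ra_r$. By Proposition \ref{propCont}, $V_r$ and $a_r$ are locally bounded and vanish at $0$, and the $a_r$ are equicontinuous. Corollary \ref{corCurves} gives
\[
X^{x,r}_{e_i}\,g_{x,r}=\sum_j(A_r)_{ji}\,X'^{f(x),rA(x)}_{e_j}\circ g_{x,r}.
\]
So the horizontal derivatives of $V_r$ are locally bounded, and the $V_r$ are equicontinuous too. By \eqref{eqApprox}, every subsequential limit $(V,a)$ as $r\to0$ satisfies, on all of $G$,
\begin{equation}\label{eqSecond}
[\hat X_i,V]-\sum_ja_{ji}\hat X_j=\kappa_i'(f(x),A(x))-\kappa_i(x,I),\qquad V(0)=0,\quad a(0)=0 .
\end{equation}

This problem has at most one solution. For the difference of two solutions, $V$ belongs to $\g$ and vanishes at $0$, so $V\in\g_0$. Then $a$ is constant, and $a(0)=0$ forces $a=0$ and $V=0$. Hence the limit exists without passing to a subsequence.

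By \eqref{eqFinite}, $V$ is smooth, and then so is $a$. The right-hand side of \eqref{eqSecond} is invariant under dilations. Uniqueness therefore gives $\delta_t^*V=tV$ and $a\circ\delta_t=ta$. Smooth pairs with this homogeneity form a finite dimensional space, on which the left-hand side of \eqref{eqSecond} is an injective linear map. So $a$, which is a linear function on $G$, is obtained from the right-hand side by a fixed linear map.

Since $\phi_{x,r}(\pm e_i)=\exp(\pm rX_i)(x)$, the derivative $X_iA(x)$ exists and equals $A(x)a(e_i)$. It is thus a smooth function of $(x,f(x),A(x))$. Together with Corollary \ref{corCurves}, this shows that $F=(f,A)$ satisfies
\[
X_iF=\Phi_i(x,F),\qquad i=1,\dots,k,
\]
with smooth $\Phi_i$. Hence $F$ is a smooth function of $t$ along any composition of flows
\[
t\mapsto\exp(t_nX_{i_n})\cdots\exp(t_1X_{i_1})(x_1).
\]
Since $D$ is bracket generating, each point has a neighborhood parameterized diffeomorphically by such a composition.
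\end{proof}

\subsection{The Case $(2,3,5)$ via Cartan Prolongation}
Let $(k,s)=(2,3)$. In this case $\Symp(D)$ is the Cartan prolongation $\pr D$ on $\mathbb PD$; see \cite{DDZ}. We use the double cover $SD$ of $\mathbb PD$, consisting of the rays in $D$. It has dimension $6$, and $\pr D=\mathcal V\oplus\mathcal C$. Here $\mathcal V$ is tangent to the fibers of $SD\to M$, and $\mathcal C$ is the characteristic line field, whose leaves are the lifts of the abnormal trajectories. Exactly one abnormal trajectory passes through each point in each horizontal direction.

The differential $A$ defines a homeomorphism $\hat f:SD\to SD'$ over $f$, which is smooth on each fiber.

\begin{lemma}\label{lemAbn}
The map $\hat f$ takes leaves of $\mathcal C$ to leaves of $\mathcal C'$.
\end{lemma}

\begin{proof}
An immersed horizontal curve is {\it rigid} if all $C^1$-close horizontal curves with the same endpoints are reparameterizations of it. By \cite{BH}, each point of an abnormal trajectory lies in a rigid subarc. By Corollary \ref{corCurves}, the image of this subarc is rigid.

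A rigid curve is a critical point of the endpoint map. Otherwise the nearby curves with the same endpoints would form a submanifold of finite codimension, while the reparameterizations have infinite codimension. Finally, for a $(2,3,5)$ distribution, every immersed critical curve lifts to a leaf of the characteristic line field \cite{BH}.
\end{proof}

A {\it chain} is a path in $SD$ made of six consecutive arcs, tangent to $\mathcal V,\mathcal C,\mathcal V,\mathcal C,\mathcal V,\mathcal C$ in this order. The chains with a given initial point, lying over $q\in M$, are parameterized by six flow times. Call a chain {\it regular} if the map from these times to the endpoint is a local diffeomorphism at that chain.

A regular chain defines a smooth function $\tau$ near its endpoint, with values in the circle $SD(q)$. Namely, $\tau(\lambda)$ is the end of the first arc of the nearby chain that ends at $\lambda$. This function is a submersion and is constant along $\mathcal C$.

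\begin{lemma}\label{lemChains}
For the flat distribution $\hat D$ and any $\lambda\in S\hat D$, there are five regular chains ending at $\lambda$ whose functions $\tau_1,\dots,\tau_5$ have independent differentials at $\lambda$.
\end{lemma}

\begin{proof}
Starting from $\lambda$, flow alternately along $\mathcal C$ and $\mathcal V$. Suppose that the first $j<6$ flows parameterize a $j$-dimensional submanifold, for some open set of times. The field used last is tangent to it. The other field is not everywhere tangent to it, because $\pr\hat D$ is bracket generating. So one more flow raises the rank. After six steps the six transported tangent vectors are independent, and reversing the path gives a regular chain ending at $\lambda$.

Let $\mathcal F(\lambda)$ be the common kernel of the forms $d\tau$ over all regular chains ending at $\lambda$. Then $\mathcal C\subseteq\mathcal F\ne T(S\hat D)$. The group $G\rtimes GL_2$ acts transitively on $S\hat D$ and preserves $\mathcal F$, so $\mathcal F$ has constant rank. Its annihilator is locally spanned by exact forms, so $\mathcal F$ is involutive. It is invariant under $\g$, since flows of $\g$ for small times take regular chains to regular chains.

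Thus $\mathcal F$ corresponds to a proper subalgebra of $\g$ containing the stabilizer of a leaf of $\mathcal C$. That stabilizer is a maximal parabolic subalgebra of $G_2$. Hence $\mathcal F=\mathcal C$.
\end{proof}

\begin{prop}\label{propCartan}
If $(k,s)=(2,3)$, then $f$ is smooth.
\end{prop}

\begin{proof}
Fix $x\in M$ and a ray $\lambda\in SD(x)$, and work in the charts defining $g_{x,r}$. As $r\to0$, both rescaled distributions converge to $\hat D$ in $C^\infty_{loc}$. The lift $\hat g_{x,r}$ converges locally uniformly to the identity.

Take the five chains of Lemma \ref{lemChains}, with initial points $\lambda_i$ over $q_i$. Regularity is an open condition. So for small $r$, the nearby chains of the rescaled $D$ starting at $\lambda_i$ define smooth functions $\tau_i$ on a fixed neighborhood of $\lambda$. The nearby chains of the rescaled $D'$ starting at $\hat g_{x,r}(\lambda_i)$ likewise define functions $\tau_i'$. Each of the two systems of functions gives coordinates on the $5$-dimensional local space of abnormal trajectories.

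By Lemma \ref{lemAbn}, $\hat g_{x,r}$ takes chains to chains. It changes their flow times only slightly, since it is close to the identity. Consequently, near $\lambda$,
\[
\tau_i'\circ\hat g_{x,r}=A_r(q_i)\circ\tau_i,\qquad i=1,\dots,5 .
\]
Each $A_r(q_i)$ is a fixed linear map acting on a circle of rays. So $f$ induces a smooth map between the local spaces of abnormal trajectories, near every $\lambda$.

For $y$ near $x$ and $i=1,2$, let $\ell_i(y)$ be the abnormal trajectory through $y$ tangent to $X_i(y)$. By the above, the curves $f(\ell_i(y))$ have parameterizations $c_i(y,t)$ that are smooth in $(y,t)$. They meet at $f(y)$, for parameter values $(t_1,t_2)$ depending continuously on $y$. At $y=x$ their velocities there are independent.

Compose the equation $c_1(y,t_1)=c_2(y,t_2)$ with a submersion to $\R^2$ whose differential is injective on $D'(f(x))$. The implicit function theorem shows that $(t_1,t_2)$ is a smooth function of $y$. Hence so is $f(y)=c_1(y,t_1)$.
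\end{proof}

Propositions \ref{propTrivial} and \ref{propCartan} prove Theorem \ref{thmCurved}.

\subsection{Consequences for the Equivalence Problem}
A rank $2$ distribution with free symbol of step at least $3$ is equiregular and has $5$-dimensional cube. By \cite{DayZ}, it is of maximal class at every point. So the normal Cartan connection of \cite{DDZ} is defined over every point of the manifold. Since smooth equivalences are locally bi-Lipschitz, Theorem \ref{thmCurved} gives the following.

\begin{corollary}\label{corFinal}
Let $D$ and $D'$ be germs of rank $2$ distributions of maximal growth in one of the dimensions $n=5,8,14,23,\ldots$ of the free nilpotent Lie algebras of step at least $3$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item their Carnot--Carath\'eodory metrics are quasiconformally equivalent;
\item these metrics are bi-Lipschitz equivalent;
\item $D$ and $D'$ are smoothly equivalent.
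\end{enumerate}
Every quasiconformal equivalence lifts to an isomorphism of the normal Cartan geometries of $\Symp(D)$ and $\Symp(D')$. In particular, a $(2,3,5)$ distribution is locally quasiconformal to its tangent cone if and only if its Cartan quartic vanishes identically.
\end{corollary}

The last statement uses Cartan's flatness criterion \cite{Cartan}. For two rolling spheres of different radii, the quartic vanishes exactly when the ratio of the radii is $3$ \cite{BM}. This gives the example stated in the introduction.

\end{document}
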